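\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{maintheorem}{Theorem~\ref{thm:main}}
\newtheorem*{mainlemma}{Lemma~\ref{lem:key}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{The minimum dilatation of pseudo-Anosov $n$-braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The minimum dilatation of pseudo-Anosov $n$-braids is determined for every $n$, including the six open cases $n=10,12,14,18,22,26$. For $n\ge5$ it is attained by exactly two braids up to conjugacy, full twists and inversion.
\end{abstract}
\maketitle

\section{Introduction}
An $n$-braid defines a mapping class of the $n$-punctured disk. Shrinking the boundary circle to a point, we obtain a mapping class of a sphere with $n+1$ punctures which fixes one of them, the \emph{boundary puncture}. Only the full twists are lost in this passage. The braid is \emph{pseudo-Anosov} if this class contains a pseudo-Anosov homeomorphism, and its \emph{dilatation} is that of the homeomorphism.

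\subsection*{Pseudo-Anosov homeomorphism}
We fill in the punctures and regard a pseudo-Anosov homeomorphism $f$ as an orientation preserving affine map of a singular flat sphere. It multiplies horizontal lengths by its dilatation $\lambda>1$ and vertical lengths by $\lambda^{-1}$. A point of cone angle $k\pi$ has $k$ horizontal and $k$ vertical \emph{prongs}. Thus a regular point is 2-pronged, and a 1-prong singularity must be a puncture.

We use the following standard facts~\cite{FLP}. Every infinite horizontal or vertical half-leaf is dense. No horizontal or vertical segment has periodic points at both ends. Every fixed point has index at most $1$, so by the Lefschetz formula $f$ has at least two fixed points on the sphere.

\subsection*{Main question}
Let $\delta_n$ denote the least dilatation of a pseudo-Anosov $n$-braid, $n\ge3$.
\begin{question}
What is $\delta_n$, and which braids attain it?
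\end{question}
The answer is expressed by the following numbers. For positive integers $a,b$ let $\lambda_{a,b}$ be the unique zero greater than $1$ of
$$
x^{a+b}-2x^a-2x^b+1=(x^a-2)(x^b-2)-3 .
$$
Put $(a_6,b_6)=(2,3)$ and $(a_{10},b_{10})=(4,5)$, and for all other $n\ge3$ put
$$
(a_n,b_n)=\begin{cases}(k,\ k+1)& n=2k+1,\\ (2k-1,\ 2k+1)& n=4k,\\ (2k-1,\ 2k+3)& n=4k+2.\end{cases}
$$

\subsection*{Related results}
The value of $\delta_3$ is classical. Ham and Song~\cite{HS} found $\delta_5=\lambda_{2,3}$ by a computer search in folding automata, and corrected the proof of $\delta_4=\lambda_{1,3}$ given in~\cite{KLS}. Lanneau and Thiffeault~\cite{LT} found $\delta_n$ for $n\le8$ using the Lefschetz formula.

Hironaka and Kin~\cite{HK} for odd $n$, and Venzke~\cite{V} for even $n\ne6,10$, constructed $n$-braids of dilatation $\lambda_{a_n,b_n}$. Kin and Takasawa~\cite{KT} showed that these examples come from fibrations of the magic manifold, and solved the minimum problem among the genus zero fibers of that manifold.

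The strongest previous result is due to Tsang and Zeng~\cite{TZ}. By a computer assisted case analysis they showed that the examples above are minimal whenever the $n$-th power of their dilatation is less than $14.5$. This left $\delta_n$ unknown exactly for $n=10,12,14,18,22,26$. In their range they also found the singularity data of the minimizers, but left their classification open.

\subsection*{Outline}
We settle both parts of the question.

\begin{maintheorem}
For every $n\ge3$ we have $\delta_n=\lambda_{a_n,b_n}$. For $n\ge5$ exactly two $n$-braids attain $\delta_n$, up to conjugacy, full twists and inversion.
\end{maintheorem}

The two braids define the same homeomorphism of the sphere. They differ in which of its two fixed points is the boundary puncture. The new values are as follows.
$$
\begin{array}{c|cccccc}
n&10&12&14&18&22&26\\ \hline
(a_n,b_n)&(4,5)&(5,7)&(5,9)&(7,11)&(9,13)&(11,15)\\
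\delta_n\approx&1.34372&1.25141&1.22257&1.16432&1.13071&1.10869
\end{array}
$$
The minimum dilatations on punctured spheres and among hyperelliptic maps follow (Corollary~\ref{cor:sphere}).

The theorem is deduced from Theorem~\ref{thm:gap}, which classifies the pseudo-Anosov maps of the sphere with $\lambda^m\le96/5=19.2$. Here $m$ is the number of 1-prong singularities away from two chosen fixed points. The proof of that classification uses neither a computer nor the earlier lower bounds. It gives the lower bound for every $n$ except $4$ and $6$, where we quote~\cite{HS,LT}. In particular it gives proofs by hand of the value of $\delta_5$ and of the values found in~\cite{TZ}.

We cut the sphere into bigons along the prongs at the two fixed points, and factor $f$ into elementary changes of this decomposition. The following estimate then leaves only a few configurations to examine.

\begin{mainlemma}
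Suppose that $\lambda^m\le96/5$. If $f^q$, $q\ge1$, fixes the prongs at one of the two chosen fixed points, then $\lambda^q>15/7$. In particular $q>m/4$.
\end{mainlemma}

Several ideas are borrowed. Markov partitions built from stable and unstable stars underlie the train tracks of Hironaka and Tsang~\cite{HT}, and our trees are dual to the floral train tracks of~\cite{TZ}. The puncture cycles and paired arrows of Section~2 correspond to the filament curves of~\cite{TZ} and the doubled edges entering them. Our flips are a variant of Rauzy induction and of the foldings in~\cite{HS}. Lemma~\ref{lem:prob} is a probabilistic form of McMullen's clique polynomial estimate~\cite{McM}. The proof of Lemma~\ref{lem:key} was suggested by the lobe dynamics of homoclinic tangles~\cite{E,RK}.

Section~2 sets up the decomposition and Section~3 proves the theorems. Section~4 verifies the elementary inequalities that are needed.

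\section{Frames and flips}
Let $f$ be a pseudo-Anosov homeomorphism of the sphere with dilatation $\lambda$, and put $t=\lambda^{-1}$. Choose distinct fixed points $N$ and $S$, the \emph{poles}, with $a\ge1$ and $b\ge1$ prongs. Among the singularities other than the poles, let $m$ be the number with one prong and let $Z$ be the set of those with at least three. Put $s=|Z|$ and $e=\sum_{z\in Z}(k_z-2)$, where $z$ has $k_z$ prongs. Then $s\le e$.

\subsection*{Frames}
Let $V$ be a union of initial segments of the $a$ vertical prongs at $N$, and $H$ a union of initial segments of the $b$ horizontal prongs at $S$. The free ends of the segments are called \emph{tips}. The pair $(V,H)$ is a \emph{frame} if $V\cap H$ is the set of all tips and no point is a tip of both $V$ and $H$. The $a+b$ points of $V\cap H$ are the \emph{junctions}; each is shaped like a letter T.

A \emph{bigon} is a disk with one vertical side, one horizontal side and two right-angled corners. By the Gauss--Bonnet formula, the prong numbers of its interior singularities satisfy $\sum(2-k)=1$. So every bigon contains a 1-prong singularity.

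\begin{lemma}
A frame cuts the sphere into $a+b$ bigons, and $m=a+b+e$.
\end{lemma}
\begin{proof}
The connected graph $V\cup H$ has $a+b+2$ vertices and $2(a+b)$ edges, hence $a+b$ faces. Since $V$ and $H$ are trees, every face has both vertical and horizontal sides, and so at least two corners. There are only $2(a+b)$ corners, so every face is a bigon. Now sum $\sum(2-k)=1$ over the faces.
\end{proof}

A bigon of a frame is an \emph{$N$-bigon} if its vertical side passes through $N$, and an \emph{$S$-bigon} if its horizontal side passes through $S$. A side cannot turn around a tip, so it passes through a pole at most once. Hence there are $a$ $N$-bigons and $b$ $S$-bigons, one for each sector at a pole. In particular \emph{a frame has a bigon of neither kind if and only if it has one of both kinds}.

\subsection*{Flips}
Take a prong of $H$ which carries a tip of $V$. Let $J_0$ be its own tip, and let $J_1$ be the tip of $V$ on it closest to $J_0$. Delete $(J_1,J_0]$ from $H$. Then prolong $V$ beyond $J_1$ until it meets the shortened $H$, at a point $J'$. The result is a frame, and we call this move a \emph{flip}.

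On one side, $[J_1,J_0]$ is the whole horizontal side of a bigon $D_1$. On the other, it is a proper part of the horizontal side of a bigon $D_2$, with corners $J_0$ and, say, $J_2$. The flip merges $D_1$ and $D_2$, and cuts their union along $[J_1,J']$ into two bigons:
\begin{itemize}
\item $D_1'$ has corners $J_1,J'$, and its vertical side is $[J_1,J']$;
\item $D_2'$ has corners $J',J_2$, and its vertical side consists of $[J',J_1]$ and the vertical sides of $D_1$ and $D_2$.
\end{itemize}
Note that $D_1$ is never an $S$-bigon and $D_1'$ is never an $N$-bigon.

\begin{prop}
There are frames $\Phi_j=(V_j,H_j)$, $j\in\mathbb Z$, and an integer $F\ge1$ such that $\Phi_{j+1}$ is obtained from $\Phi_j$ by a flip and $\Phi_{j+F}=f^{-1}(\Phi_j)$.
\end{prop}
\begin{proof}
Start with horizontal segments at $S$ of a common length, chosen so that their tips avoid the vertical prongs at $N$. Follow each vertical prong at $N$ until it first meets them; this gives $V$. Prolong each horizontal segment until it next meets $V$; this gives $H$. Then $(V,H)$ is a frame with $f(V)\subset V$ and $H\subset f(H)$.

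It suffices to join a frame $(V,H)$ by flips to any frame $(V^*,H^*)$ with $V\subset V^*$ and $H^*\subset H$. If $V\ne V^*$, some tip of $V$ is interior to $V^*$ and therefore not interior to $H^*$. The outermost tip $J_1$ of $V$ on the same horizontal prong is not interior to $H^*$ either, so it is not a tip of $V^*$. The flip at $J_1$ thus preserves both inclusions. The process stops because $V^*\cap H$ is finite. When $V=V^*$, the tips of $H^*$ are points of $H$ interior to $V$, so $H=H^*$.
\end{proof}

We fix such a sequence. As $j\to\infty$, $H_j$ shrinks to $S$ and $V_j$ exhausts the vertical prongs at $N$. So every bigon and every junction eventually disappears.

\begin{remark}\label{rem:sym}
A flip read backwards is a flip with the roles of $V$ and $H$ exchanged. Hence the same frames in reverse order serve for $(f^{-1},S,N)$ in place of $(f,N,S)$.
\end{remark}

Call a flip \emph{crossing} if $D_1$ is an $N$-bigon and $D_2$ is an $S$-bigon.

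\begin{lemma}\label{lem:types}
In every flip, $D_2$ is an $S$-bigon or $D_2'$ is an $N$-bigon. If $f$ is transitive on the prongs at each pole, the sequence is of one of three types.
\begin{itemize}
\item \emph{Separated:} every bigon is of exactly one kind, and every flip is crossing.
\item \emph{Parallel:} in every frame the $N$-bigons are the $S$-bigons, and $a=b$.
\item \emph{Mixed:} some bigon is of both kinds, some flip is crossing, and $F\ge3$.
\end{itemize}
\end{lemma}
\begin{proof}
At one of the two corners at $J_0$, both sides head towards their poles. If neither side reached its pole, both prongs would continue beyond the other corner of that bigon, which would then not be a tip. So $D_1$ or $D_2$ has a pole on its boundary, and the first claim follows.

If no bigon is of both kinds, the sequence is separated. Suppose that some bigon is of both kinds. A sector at $N$ and a sector at $S$ can come together in one bigon only through a crossing flip. If there is no such flip, two such sectors share a bigon in all earlier frames, hence by periodicity in all frames. By transitivity the sequence is parallel.

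It remains to show $F\ge3$ when there is also a crossing flip. Give each junction the intersection sign of $V$ and $H$, both oriented away from their poles. The two corners of a bigon have the same sign if and only if the bigon is of exactly one kind. Hence both signs occur, and $J_0,J_1$ have the same sign in a crossing flip. Follow the tip of $H_j$ on one prong through $bF$ flips. Modulo $f$, it takes part in each flip once and visits every junction. Its sign therefore changes at least twice and is kept at least once.
\end{proof}

For a flip $\phi$ of a separated sequence, let $\nu_N\phi$ be the next flip involving the $N$-bigon $D_2'$, and $\nu_S\phi$ the next flip involving the $S$-bigon $D_1'$.

\begin{lemma}\label{lem:commute}
In a separated sequence $J_1(\nu_N\phi)=J'(\phi)=J_2(\nu_S\phi)$, and $\nu_N\nu_S=\nu_S\nu_N$.
\end{lemma}
\begin{proof}
The vertical side of $D_2'$ passes through $J',J_1,N,J_0,J_2$ in this order, and the horizontal side of $D_2$ through $J_0,J_1,S,J',J_2$. So $J_0$ is the corner of $D_1$ farther from $S$, and the corner of $D_2$ nearer to $N$. The corner of $D_2'$ farther from $S$ is $J_2$, and the corner of $D_1'$ nearer to $N$ is $J_1$. Hence
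$$
(J_0,J_1)(\nu_N\phi)=(J_2,J')(\phi),\qquad (J_0,J_2)(\nu_S\phi)=(J_1,J')(\phi).
$$
Both $\nu_N\nu_S\phi$ and $\nu_S\nu_N\phi$ are thus the flip which deletes $J'(\phi)$.
\end{proof}

\subsection*{Trees}
The vertical prongs of its interior singularities cut a bigon into rectangles. Collapsing the vertical leaves turns the bigon into a metric tree. Each rectangle becomes an edge $\varepsilon$, whose length $w(\varepsilon)$ we call its \emph{width}. The vertical side becomes a vertex of valence one, the \emph{root}, and a $k$-prong singularity becomes a vertex of valence $k$. The horizontal side runs twice over every edge.

We orient the edges upwards, away from the root. An edge is an \emph{end edge} if its upper vertex is a 1-prong singularity, and \emph{inner} if that vertex is in $Z$. Joining the trees of $\Phi_j$ at their roots gives a tree $\mathcal T_j$ with $m$ end edges and $s$ inner edges.

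Since $H_{j+1}\subset H_j$, the identity of the sphere induces a map $\mathcal T_j\to\mathcal T_{j+1}$. It fixes the vertices and sends each edge to an edge path of the same length. Write $T_i,T_i'$ for the trees of $D_i,D_i'$; the map is the identity on all other trees. The images of the root edges of $T_1$ and $T_2$ start in $T_2'$. An image path passes from one of $T_1',T_2'$ to the other whenever it returns to the root, since it then crosses $[J_1,J']$. The horizontal side of $D_2$ is made of those of $D_1$, $D_1'$ and $D_2'$. Therefore
\begin{equation}\label{eq:tour}
\text{$T_2$ covers each edge of $T_1'\cup T_2'$ exactly once more than $T_1$ does.}
\end{equation}

\subsection*{The transition graph}
The \emph{states} of the directed graph $\Gamma$ are the pairs $(j,\varepsilon)$ with $\varepsilon$ an edge of $\mathcal T_j$, where $(j,\varepsilon)$ is identified with $(j+F,f^{-1}\varepsilon)$. There is one \emph{arrow} $\varepsilon\to\varepsilon'$ for each passage of the image of $\varepsilon$ over the edge $\varepsilon'$ of $\mathcal T_{j+1}$. Its \emph{sign} records the direction of the passage, and its \emph{probability} is $w(\varepsilon')/w(\varepsilon)$. The probabilities of the arrows leaving a state add up to $1$.

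A closed walk with $cF$ arrows has \emph{length} $c$. The product of its probabilities is $t^c$, its \emph{weight}, and the product of its signs is its sign. A \emph{cycle} is a closed walk without repeated states. It is \emph{inner} if all its states are. Two walks \emph{meet} if they share a state. An inner cycle has length at most $s$, and two inner cycles of total length greater than $s$ meet. A long enough horizontal segment crosses every rectangle of a given frame, so $\Gamma$ is strongly connected and its cycle lengths have no common factor.

The image of an end edge finishes with an end edge; we call the corresponding arrow \emph{final}. The final arrows form disjoint \emph{puncture cycles} of total length $m$. Every other passage over an end edge is part of a round trip. So the other arrows into end edges come in \emph{pairs}, with the same source, the same target and opposite signs.

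A cycle which is neither inner nor a puncture cycle is called \emph{ordinary}. It uses an arrow of some pair. Order the pairs once and for all, and exchange the arrows in the first pair used by an ordinary cycle $C$. This gives its \emph{twin} $C'$, an ordinary cycle with the same states and the opposite sign. Clearly $C''=C$.

The germ of each of the following prongs lies in one rectangle of every frame, and so traces a closed walk whose length is the period of the prong.
\begin{itemize}
\item The horizontal prongs at $N$ give disjoint \emph{$A$-cycles} of total length $a$. Their states are the root edges of the $N$-bigons.
\item The vertical prongs at $S$ give disjoint \emph{$B$-cycles} of total length $b$. Their states are one edge from each $S$-bigon.
\item The horizontal prongs at points of $Z$ give the \emph{$Q$-walks}. Together they visit each edge once for each of its vertices in $Z$. If $z$ has period $p$, its $Q$-walks have length at most $k_zp\le3(k_z-2)p\le3e$.
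\end{itemize}
All these walks are positive, because a power of $f$ fixing a prong preserves the horizontal direction along it.

An infinite walk determines a single point of its first edge, since widths tend to $0$. For the three kinds of walks above this point is the root, an interior point, and a vertex in $Z$, respectively. For a puncture cycle it is a 1-prong singularity. Hence walks of different kinds never coincide, even after repetition. In particular a $Q$-walk, which visits each end edge at most once, contains no puncture cycle.

\begin{lemma}\label{lem:prob}
Let $\mathcal G_1,\dots,\mathcal G_r$ be disjoint sets of cycles such that any two cycles in the same set meet. Let $\omega_i$ be the total weight of $\mathcal G_i$, and $\Pi=\prod_i(1-\omega_i)$. Then each $\omega_i\le1$, and the following hold.
\begin{enumerate}
\item If all the cycles are ordinary, then $t^m\le\Pi$.
\item If one is inner, of weight $w$, and the rest are ordinary, then $t^m(1-w)\le\Pi$.
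\item If an ordinary cycle of weight $w$ meets all the cycles, and neither it nor its twin is among them, then $2w\le\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let each state independently choose one outgoing arrow with the given probabilities. A cycle is chosen with probability equal to its weight. Distinct cycles which meet exclude each other, so some cycle of $\mathcal G_i$ is chosen with probability $\omega_i$.

Conditioning on a cycle being chosen rules out the other cycles meeting it and does not affect the rest. So it cannot lower the probability that no member of a given family of other cycles is chosen. By induction on $r$, no cycle of $\bigcup\mathcal G_i$ is chosen with probability at most $\Pi$.

This event occurs in (1) if all final arrows are chosen. It occurs in (2) if moreover the inner cycle is not chosen. It occurs in (3) if the extra cycle or its twin is chosen.
\end{proof}

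\section{Determination of the minimum dilatation}
Put $\theta=5/96$ and $\mu=t^m$. Up to and including Theorem~\ref{thm:gap} we assume $\lambda^m\le96/5$, that is, $\mu\ge\theta$. We begin with the estimate announced in the introduction.

\begin{lemma}\label{lem:key}
Suppose that $\lambda^m\le96/5$. If $f^q$, $q\ge1$, fixes the prongs at one of the two chosen fixed points, then $\lambda^q>15/7$. In particular $q>m/4$.
\end{lemma}
\begin{proof}
The last claim follows from $(15/7)^4>96/5$. By Remark~\ref{rem:sym} we may assume that the fixed point is $N$. Suppose that $X=t^q\ge7/15$.

Consider the horizontal leaves which contain no pole or singularity. A \emph{bridge} of $\Phi_j$ is a segment $c$ of such a leaf between consecutive intersections with $V_j$. Its \emph{size} is $\lambda^{j/F}$ times its length. Sizes are bounded away from $0$, as a bridge crosses a rectangle. Its \emph{lifetime} is $(j'-j)/F$, where $\Phi_{j'}$ is the first later frame of which $c$ is not a bridge.

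A bridge and a part of the vertical side of its bigon bound a smaller bigon, its \emph{cap}. The cap does not change during the lifetime. Two caps in one frame are nested or have disjoint interiors. Since $f$ preserves area,
\begin{equation}\label{eq:caps}
\text{distinct $f$-iterates of $c$ which are bridges of one frame have disjoint caps.}
\end{equation}
Looking away from $N$, each prong of $V_j$ has a left and a right side. A bridge is \emph{left} or \emph{right} if both of its ends are on sides of that name; they are then on the same prong. Otherwise the cap has $N$ on its boundary, and the bridge is \emph{central}. A bridge is \emph{long} if it is central, or if the distances of its ends from $N$ have ratio greater than $\lambda^q$. We need three facts.

(i) \emph{A long bridge has lifetime at most $q$.} Otherwise $c$ and $f^q(c)$ are bridges of the same frame, and their caps overlap, contrary to~\eqref{eq:caps}.

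(ii) \emph{The lifetimes of a left and a right bridge add up to at most $m$.} If $c$ has lifetime $\tau$, then on average over $F$ consecutive frames at least $\tau$ iterates of $c$ are bridges. Left caps are disjoint from right caps, and every cap contains a 1-prong singularity. So (ii) follows from~\eqref{eq:caps}.

(iii) \emph{A bridge of lifetime $\tau$ is cut into at least three bridges.} Both of its ends lie on the boundary of $D_2'$ for the flip which cuts it. So its first and last pieces arrive at $[J_1,J']$ on the same side, and some middle piece lies in $D_1'$, with both ends on the other side. The size of the bridge is at least $t^\tau$ times the sum of the sizes of these three pieces. Up to exchanging left and right, the possibilities are
$$
\begin{array}{lll}
\text{bridge}&\text{first and last pieces}&\text{middle piece}\\ \hline
\text{central}&\text{central and left}&\text{right}\\
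\text{left}&\text{both left}&\text{right}\\
\text{left}&\text{both central}&\text{left.}
\end{array}
$$
In the second row, $(J_1,J']$ lies farther from $N$ than both ends of the bridge. So if the bridge is long, one of the two left pieces is long. If $\tau>q$, both are long, since then $(J_1,J']$ lies beyond $f^{-q}(V_j)$.

By the table, both left and right bridges exist. Let $\alpha_L,\alpha_R,\beta,\gamma$ be the infima of the sizes of left, right, long and central bridges, with $\inf\emptyset=\infty$. Rescale so that $\alpha_L+\alpha_R=1$, and put $\alpha=\min(\alpha_L,\alpha_R)$. From (i) and (iii),
$$
\gamma\ge X(\gamma+1),\qquad \beta\ge\min\{X(\beta+1),\ X(2\gamma+\alpha)\}.
$$
Thus $\gamma\ge7/8$, and
\begin{equation}\label{eq:beta}
\beta\ge49/60,\qquad\text{with }\beta\ge7/8\text{ if }\alpha\ge1/8 .
\end{equation}

Let $x_L,x_R$ be the infima of $t^\tau$ over left and over right bridges. By (ii), $x_Lx_R\ge\theta$. By (iii), either
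$$
\alpha_L\ge x_L(2\beta+\alpha)\qquad\text{or}\qquad \alpha_L\ge\max(X,x_L)\,(1+\alpha_L),
$$
where the second alternative comes from the second row with $\tau\le q$. The same holds on the right.

The second alternative gives $\alpha_R\le1/8$ and $x_L<1/2$, hence $x_R>2\theta$. On the right only the first alternative is then possible, and it gives $\alpha_R>4\theta\beta>1/8$, a contradiction. So the first alternative holds on both sides. Multiplying,
$$
\alpha(1-\alpha)\ge\theta(2\beta+\alpha)^2 .
$$
If $\alpha<1/8$, this contradicts~\eqref{eq:beta}, since $7/64<\theta(49/30)^2$. If $\alpha\ge1/8$, it gives $96\alpha(1-\alpha)\ge5(7/4+\alpha)^2$. This reads $101\alpha^2-\frac{157}2\alpha+\frac{245}{16}\le0$, which is impossible because the discriminant is $-24$.
\end{proof}

\begin{lemma}
The map $f$ is transitive on the prongs at each pole.
\end{lemma}
\begin{proof}
Suppose that it is not transitive at $N$, say. By Lemma~\ref{lem:key}, $a>m/2$ and $b>m/4$, so $s<m/4$. All $A$- and $B$-cycles are longer than $s$, hence ordinary. Take two $A$-cycles and one $B$-cycle, each with its twin. The three lengths add up to at most $m$. Lemma~\ref{lem:prob}(1) and the inequality of the means give $\mu\le(1-2\mu^{1/3})^3$. Hence $\mu\le1/27<\theta$.
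\end{proof}

So there is a single $A$-cycle $A$ and a single $B$-cycle $B$, and Lemma~\ref{lem:types} applies. From now on $X=t^a$, $Y=t^b$ and $u=t^e$. We have
\begin{equation}\label{eq:basic}
XYu=\mu\ge\theta,\qquad X,Y<7/15,\qquad s\le e<m/2<2\min(a,b).
\end{equation}
We shall often use the inequality $(c-x)(1-y)\le(\sqrt c-\sqrt{xy})^2$, valid for $c,x,y\ge0$. The next two propositions show that $Z$ is empty.

\begin{prop}\label{prop:ord}
If $A$ and $B$ are both ordinary, then $Z$ is empty.
\end{prop}
\begin{proof}
Suppose that $Z\ne\emptyset$. If $A$ meets $B$, Lemma~\ref{lem:prob}(1) gives
$$\mu\le1-2X-2Y\le1-4\sqrt{\mu/u},$$
so $u>0.9$. Some $Q$-walk visits an end edge, and so contains an ordinary cycle of length at most $3e$. With its twin this gives $2u^3\le1$, a contradiction.

Hence $A$ and $B$ do not meet. Some $N$- or $S$-bigon contains a point of $Z$. Otherwise there would be a bigon of neither kind, hence one of both kinds, and its only edge would lie on $A$ and $B$. So some $Q$-walk $Q$ meets $A$ or $B$. The argument is the same in both cases; say it meets $A$.

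If $Q$ used only arrows of $A$ and $A'$, it would equal one of them, because it visits an end edge at most once. But $Q\ne A$, and $A'$ is negative. Therefore $Q$ contains a cycle $C\ne A,A'$ which meets $A$.

If $C$ is ordinary, apply Lemma~\ref{lem:prob}(1) to $\{A,A',C,C'\}$ and $\{B,B'\}$:
$$
\mu\le(1-2u^3-2X)(1-2Y),\qquad\text{so}\qquad \sqrt\mu+2\sqrt{\mu/u}\le\sqrt{1-2u^3}.
$$
This contradicts Lemma~\ref{lem:num}(1). If $C$ is inner, its weight $w$ is at least $u$. Lemma~\ref{lem:prob}(2) gives $\mu(1-w)\le(1-w-2X)(1-2Y)$, so $2\sqrt{\mu/u}\le(1-\sqrt\mu)\sqrt{1-u}$. Then $u(1-u)\ge4\theta/(1-\sqrt\theta)^2>1/4$, which is absurd.
\end{proof}

\begin{prop}\label{prop:inner}
Neither $A$ nor $B$ is inner.
\end{prop}
\begin{proof}
If $B$ is inner, every $S$-bigon contains a point of $Z$, so the $A$-cycle of $(f^{-1},S,N)$ is inner. It is therefore enough to derive a contradiction when $A$ is inner. In that case $a\le s\le e<2a$. By~\eqref{eq:basic}, $X\ge u$ and $Xu>15\theta/7>1/9$. Hence
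\begin{equation}\label{eq:third}
X>1/3,\qquad 2X+u\ge3\sqrt{Xu}>1 .
\end{equation}

\smallskip
\emph{Step 1. The upper vertices of the edges of $A$ form one orbit $O\subset Z$, of period $a$.}

Fix a sector at $N$. Let $E_j$ be the bigon of $\Phi_j$ containing it, $r_j$ its root edge, and $v_j\in Z$ the upper vertex of $r_j$. We have $E_{j+aF}=f^{-a}(E_j)$, and the $N$-bigons of $\Phi_0$ are the $f^i(E_{iF})$, $0\le i<a$. Since $s<2a$, among any $aF$ consecutive indices there is one for which $E_j$ contains only one point of $Z$.

Suppose that $v=v_j$ leaves the bigon later, and let $j'>j$ be the first index with $v\notin E_{j'}$. We may take $j$ to be the last index before $j'$ with $v_j=v$. Then $j'\le j+aF$ by the previous paragraph.

Let $d_i$ be the distance from the root to $v$ in $\mathcal T_i$. It does not increase with $i$, and $d_{i+pF}=t^pd_i$, where $p\le e$ is the period of $v$. The arc from the root to $v$ in $\mathcal T_{j'-1}$ is mapped to a path which starts along $r_{j'}$ and ends in another tree. This path runs twice over $r_{j'}$. Thus
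$$
2X\,w(r_j)\le2w(r_{j'})\le d_{j'-1}-d_{j'}\le(1-t^p)\,d_{j'-1}\le(1-u)\,w(r_j),
$$
contrary to~\eqref{eq:third}. So no $v_j$ ever leaves. Since $E_j$ recurrently contains just one point of $Z$, all the $v_j$ coincide. This point is fixed by $f^a$, and its first $a$ iterates lie in different $N$-bigons.

\smallskip
\emph{Step 2. The points of $O$ have three prongs, which $f^a$ rotates, and $B$ is ordinary.}

The image of $r_j$ in $\mathcal T_{j+aF}$ joins the two ends of $r_{j+aF}$, so it covers that edge an odd number of times. Since $3X>1$, it does so once. Hence \emph{$A$ is the only closed walk of length $a$ through any of its states}.

The points of $O$ have three prongs because $e<2a$. If $f^a$ fixed these prongs, there would be a $Q$-walk of length $a$ meeting $A$, which is impossible.

If $B$ were inner, Step~1 for $(f^{-1},S,N)$ would give an orbit of period $b$ in $Z$. As $a+b>s$, this orbit would be $O$, and $B$ would meet $A$. Then $B$ would have length $a$, which is again impossible.

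\smallskip
\emph{Step 3. $Z=O$.}

Suppose that $Z_1=Z\setminus O$ is not empty. Put $e_1=e-a\ge|Z_1|$ and $u_1=t^{e_1}$. Since $X^2Yu_1\ge\theta$, we get from~\eqref{eq:basic}
\begin{equation}\label{eq:u1}
u_1>1/2,\qquad 2Yu_1>0.478 .
\end{equation}
Call a cycle \emph{short} if its length is at most $e_1$. Two distinct short cycles cannot meet, and in particular no short cycle is ordinary.

Let $I$ be the set of inner states not on $A$, that is, of edges with upper vertex in $Z_1$. Take $v\in Z_1$, of period $p\le e_1$, such that in some frame the vertex just below $v$ is the root or lies in $O$. After $pF$ flips, the edge below $v$ is mapped over the edge below $v$, because no point of $O$ ever lies above $v$. So some state in $I$ lies on a short cycle.

Among such states choose $h$ with the largest number of edges below it. Let $v$ now be its upper vertex and $C_0$ a short cycle through it; $C_0$ is inner. Let $Q$ be the $Q$-walk of the prong at $v$ which enters $h$. Its length is at most $3e_1$.

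Suppose that $Q$ only runs around $C_0$. Then the prongs at $v$ have period at most $e_1$. So an edge just above $v$ lies on a short cycle contained in a $Q$-walk. This cycle is neither ordinary nor a puncture cycle, so the edge is in $I$, contrary to the choice of $h$.

Hence $Q$ contains a cycle $C_1\ne C_0$ meeting $C_0$. Its edges have a vertex in $Z_1$, so it avoids $A$. If it were inner, it would lie in $I$ and be short. So $C_1$ is ordinary.

By~\eqref{eq:u1}, $u_1+2Y>1$, so $B$ does not meet $C_0$. In particular $C_1\ne B,B'$. Lemma~\ref{lem:prob}(2) for $\{C_0,C_1,C_1'\}$ and $\{B,B'\}$ gives
$$
\theta\le\Bigl(1-\frac{2u_1^3}{1-u_1}\Bigr)\Bigl(1-\frac{0.478}{u_1}\Bigr),
$$
contrary to Lemma~\ref{lem:num}(2).

\smallskip
\emph{Step 4. The case $Z=O$.}

Now $X^2Y\ge\theta$. The tree of an $N$-bigon is a tripod, and every other tree is a single edge. There is one $Q$-walk $Q$. It is an ordinary cycle of length $3a$ through all the tripod edges.

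Given a tripod, name its edges $r,\ell_1,\ell_2$ in the order in which $Q$ visits them, with $r$ the root edge. We use the same letters for their widths. Let $G$ be the map given by $aF$ flips followed by $f^a$; it multiplies lengths by $X^{-1}$. The path $G(r)$ starts along $r$ and finishes at the center of the tripod along $\ell_1$. The paths $G(\ell_1)$ and $G(\ell_2)$ leave the center along $\ell_2$ and $r$. So
\begin{equation}\label{eq:tripod}
r\ge X(r+2\ell_1),\qquad \ell_1\ge X\ell_2,\qquad \ell_2\ge Xr .
\end{equation}

Suppose that the sequence is parallel. Then $X=Y\ge\theta^{1/3}>0.37$. By Step~2, $B$ avoids $A$, so it passes through $\ell_i$ for $i=1$ or $2$. Because of $B$ and $B'$, the path $G(\ell_i)$ covers $\ell_i$ twice. To do so it must return to the center, so it also covers its first edge twice. Thus $\ell_1\ge2X(\ell_1+\ell_2)$ or $\ell_2\ge2X(\ell_2+r)$. With~\eqref{eq:tripod}, either one gives $(1-X)(1-2X)\ge4X^3$. This is false for $0.37<X<1/2$.

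For the other two types we prove
\begin{equation}\label{eq:last}
\frac{2X^3}{1-X}+2Y(1+X)\le1,
\end{equation}
which contradicts Lemma~\ref{lem:num}(3). In a crossing flip, $T_1$ and $T_2'$ are tripods, while $T_2$ and $T_1'$ are single edges, and $T_2$ lies on $B$. The arrows of $Q$ show that $T_1$ covers each edge of $T_2'$. By~\eqref{eq:tour}, $T_2$ covers each of them at least twice.

Suppose that the sequence is mixed, and take a crossing flip. Here $B$ meets $Q$. The cycle $Q$ visits $T_2'$ at intervals of length $a$, and at most one edge of $T_2'$ is on $B$. So there is an edge $\varepsilon$ of $T_2'$, not on $B$, from which $Q$ reaches $B$ within length $a$. Go from $T_2$ to $\varepsilon$ by one of two arrows, follow $Q$ until it meets $B$, and follow $B$ back to $T_2$. This gives two cycles $C_1,C_2$ of length at most $a+b$, different from $A,B,B',Q,Q'$. Apply Lemma~\ref{lem:prob}(3) to $Q$ and the sets $\{A\}$ and $\{B,B',C_1,C_2\}$. We get $2X^3\le(1-X)(1-2Y-2XY)$, which is~\eqref{eq:last}.

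Suppose that the sequence is separated. Take a flip at which $Q$ passes from an end edge to a root edge. The image of that end edge runs down to the root and continues over $T_1'$. By~\eqref{eq:tour}, $T_2$ covers $T_1'$ at least twice. Let $y$ be the width of $T_1'$, and let $r,\ell_1,\ell_2$ refer to $T_2'$. Following $Q$ from $\ell_2$ and $B$ from $T_1'$ back to this flip, we obtain
$$
\ell_2\ge X(r+y),\qquad y\ge2Y(r+y+\ell_2)\ge2Y(1+X)(r+y).
$$
With~\eqref{eq:tripod}, the first inequality gives $r\ge2X^3(r+y)/(1-X)$. Adding the bounds for $r$ and $y$ yields~\eqref{eq:last}.
\end{proof}

Thus $Z=\emptyset$, $m=a+b$ and $XY=\mu$. Every tree is a single edge. Say that a flip has \emph{order} $k\ge0$ if the image of $T_1$ returns to the root $k$ times. This path alternates between $T_2'$ and $T_1'$. Counting passages and using~\eqref{eq:tour}, the flip acts by
\begin{equation}\label{eq:order}
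T_1\mapsto(k+1)\,T_2'+k\,T_1',\qquad T_2\mapsto(k+2)\,T_2'+(k+1)\,T_1'.
\end{equation}

\begin{prop}\label{prop:one}
The sequence is separated, $F=1$, and $\lambda=\lambda_{a,b}$.
\end{prop}
\begin{proof}
Suppose that the sequence is parallel, so that $X\ge\sqrt\theta$. An $N$-bigon enters a flip only as $D_2$, and then just one of its corners is replaced. Both its left and its right corner are replaced eventually. So $A$ passes through the state $T_2$ of two flips which differ modulo $f$.

At each of them an arrow $T_2\to T_1'$ lies on a cycle, of length at most $m$, and so has probability at least $\theta$. There are at least two equally probable arrows $T_2\to T_2'$. So the arrow of $A$ has probability at most $(1-\theta)/2$. Hence $X\le(1-\theta)^2/4<0.225<\sqrt\theta$, a contradiction.

Suppose that the sequence is mixed, so that $A$ meets $B$. By~\eqref{eq:order} and Lemma~\ref{lem:types}, each of the $F\ge3$ flips has a pair of arrows $T_2\to T_2'$ with source on $B$ or target on $A$. These arrows lie on ordinary cycles. A cycle using $i$ pairs is one of $2^i$ cycles with the same states and pairs. So if $A,A',B,B'$ were the only ordinary cycles meeting $A\cup B$, they would use at most two pairs. Hence there is another ordinary cycle $C$ meeting $A\cup B$.

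If $C$ meets both $A$ and $B$, Lemma~\ref{lem:prob}(1) gives $\mu\le1-2X-2Y-2\mu$. This is false, since $3\theta+4\sqrt\theta>1$. If $C$ avoids $B$, say, its length is at most $a$. Lemma~\ref{lem:prob}(3), applied to $A$, gives $2X\le(1-2X)(1-2\theta/X)$. Thus $4X+2\theta/X\le1+4\theta$, which is false since $2\sqrt{8\theta}>1+4\theta$.

So the sequence is separated. Modulo $f$, each of $A$ and $B$ passes once through each flip. Some flip $\phi$ has positive order, since widths decrease along $A$. If a flip has order at least $2$, let $x,y$ be the widths of its $T_2',T_1'$. Then $x\ge X(3x+2y)$ and $y\ge Y(4x+3y)$. Hence $8\mu\le(1-3\sqrt\mu)^2$ with $3\sqrt\mu<1$, and $\mu<1/33$. If two flips have order $1$, each of $A$ and $B$ is one of four ordinary cycles with the same states. Lemma~\ref{lem:prob}(1) then gives $\sqrt\mu\le1-4\sqrt\mu$, so $\mu\le1/25$.

Therefore $\phi$ has order $1$ and the other $F-1$ flips have order $0$. Let $x,y$ be the widths of $T_2',T_1'$ for $\phi$. A flip of order $0$ keeps the width of its $N$-bigon and subtracts twice that width from the width of its $S$-bigon. Following $A$ and $B$ once around, we get
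$$
x=X(2x+y),\qquad y=Y(3x+2y)+2\sum_{i=1}^{F-1}t^{c_i}(2x+y).
$$
Here $f^{-c_i}\phi$ is the first flip of order $1$ reached from $\nu_S^i\phi$ by iterating $\nu_N$, so $c_i\le a+b$. Eliminating $x$ and $y$,
\begin{equation}\label{eq:char}
3XY+2\sum_{i=1}^{F-1}t^{c_i}=(1-2X)(1-2Y)\le(1-2\sqrt\theta)^2<0.3 .
\end{equation}
If $F\ge3$, the left side is at least $7\theta>0.3$. If $F=2$, then $\nu_N^2=f^{-a}$ and $\nu_S^2=f^{-b}$. By Lemma~\ref{lem:commute}, $(\nu_N\nu_S)^2=f^{-m}$, so $c_1=m/2$, and the left side exceeds $2\sqrt\theta>0.3$. Hence $F=1$, and the equality in~\eqref{eq:char} says $(\lambda^a-2)(\lambda^b-2)=3$.
\end{proof}

\begin{thm}\label{thm:gap}
Let $f$ be a pseudo-Anosov homeomorphism of the sphere with dilatation $\lambda$. Let $N\ne S$ be fixed points with $a$ and $b$ prongs, and let $m$ be the number of other 1-prong singularities. Suppose that $\lambda^m\le96/5$.
\begin{enumerate}
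\item There are no further singularities, $m=a+b$, $\gcd(a,b)=1$ and $\lambda=\lambda_{a,b}$.
\item If $a,b\ge2$, then $N$ and $S$ are the only fixed points.
\item The pair $(a,b)$ determines $(f,N,S)$ up to conjugacy by a homeomorphism, which may reverse the orientation.
\end{enumerate}
\end{thm}
\begin{proof}
Propositions~\ref{prop:ord}, \ref{prop:inner} and~\ref{prop:one} give (1) except for the common divisor. Since $F=1$, the length of every closed walk in $\Gamma$ is a sum of $a$'s and $b$'s. So $\gcd(a,b)=1$. A third fixed point would trace a closed walk of length $1$, which proves (2).

For (3), let $\phi$ be a flip and put $P_i=f^i(J'(\phi))$. We have $\nu_N=f^{-a}$ and $\nu_S=f^{-b}$. By Lemma~\ref{lem:commute}, $J_1(\phi)=P_a$ and $J_2(\phi)=P_b$. The frame following $\phi$ therefore consists of
\begin{itemize}
\item the $N$-bigons $f^i(D_2')$, $0\le i<a$, with corners $P_i,P_{i+b}$;
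\item the $S$-bigons $f^i(D_1')$, $0\le i<b$, with corners $P_i,P_{i+a}$.
\end{itemize}
Rescale the two directions so that $P_0$ is at distance $1$ from each pole along its prong. Number the prongs by iterating $f$. Then $P_i$ lies on the vertical prong $i \bmod a$ at distance $\lambda^{-i}$ from $N$, and on the horizontal prong $i\bmod b$ at distance $\lambda^i$ from $S$.

So $(a,b)$ determines the metric graph $V\cup H$ and the boundary path of every bigon. Each bigon is a rectangle with one vertical side folded in half, and is determined by its side lengths. Hence two maps $f_1,f_2$ with the same $(a,b)$ act on flat spheres which can be identified by an isometry matching the numbered prongs. Then $f_2^{-1}f_1$ is an orientation preserving isometry which fixes a segment pointwise. It is the identity.
\end{proof}

We can now answer the main question.

\begin{thm}\label{thm:main}
For every $n\ge3$ we have $\delta_n=\lambda_{a_n,b_n}$. For $n\ge5$ exactly two $n$-braids attain $\delta_n$, up to conjugacy, full twists and inversion.
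\end{thm}
\begin{proof}
For $n\ne6,10$, an $n$-braid of dilatation $\lambda_{a_n,b_n}$ is given in~\cite{HK,V}; see also~\cite[Section~1]{TZ}. For $n=6,10$, take the example with $n-1$ strands. By Theorem~\ref{thm:gap} and Lemma~\ref{lem:compare}, its second fixed point is not a puncture, and we puncture it.

The value of $\delta_4$ is proved in~\cite{HS,LT}. Let $n\ne4$, and consider an $n$-braid with $\lambda\le\lambda_{a_n,b_n}$. Let $N$ be the boundary puncture and $S$ any other fixed point. Then $m\le n$. If $n=6$, we even have $m\le5$: by~\cite[Section~6]{LT}, a pseudo-Anosov 6-braid whose six strands are all 1-pronged has dilatation greater than $\lambda_{2,3}$.

Apply Lemma~\ref{lem:compare}, with $5$ in place of $n$ if $n=6$. It shows that $\lambda^m<96/5$. By Theorem~\ref{thm:gap}, $\lambda=\lambda_{a,b}$ with $a,b$ coprime and $a+b=m$. By the same lemma, $\{a,b\}=\{a_n,b_n\}$. This proves the first claim.

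Let $n\ge5$, so that $a_n\ge2$ and $b_n\ge3$. The strands are the $m$ 1-prong singularities, together with one more fixed point if $n=6,10$; that point must be $S$. Hence $(f,N,S)$ determines the braid up to conjugacy and full twists. There are two choices for the ordered pair $(a,b)$. Both occur, because neither pole is 1-pronged and so the poles can be exchanged.

For each choice, Theorem~\ref{thm:gap}(3) leaves at most two classes under orientation preserving conjugacy. The maps $f$ and $f^{-1}$ represent different classes, since they rotate the $b_n$ prongs at one pole by opposite generators of $\mathbb Z/b_n$. So each choice gives exactly one braid up to the stated operations.
\end{proof}

\begin{coro}\label{cor:sphere}
For $n\ge5$ the minimum dilatation on the $n$-punctured sphere is $\delta_n$. For $g\ge2$ the minimum dilatation of hyperelliptic pseudo-Anosov homeomorphisms of the closed surface of genus $g$ is $\delta_{2g+2}$.
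\end{coro}
\begin{proof}
We argue as in~\cite{TZ}. Taking a fixed point as boundary puncture turns a map of the $n$-punctured sphere into a braid with $n-1$ or $n$ strands. We have $\delta_{n-1}\ge\delta_n$ by Theorem~\ref{thm:main} and Lemma~\ref{lem:compare}. Conversely, the boundary puncture of a minimal $n$-braid has at least two prongs and can be filled in. Hyperelliptic pseudo-Anosov maps are the lifts of pseudo-Anosov maps of the sphere with $2g+2$ punctures to the branched double cover.
\end{proof}

\section{Numerical estimates}
This section contains the calculations postponed above. Recall that $\theta=5/96$.

\begin{lemma}\label{lem:num}
\leavevmode
\begin{enumerate}
\item $2u^3+\theta(1+2u^{-1/2})^2>1$ for $0<u\le1$.
\item $\bigl(1-2u^3/(1-u)\bigr)(1-0.478/u)<\theta$ for $1/2<u<1$.
\item $2X^3/(1-X)+2\theta(1+X)/X^2>1$ for $0<X<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In terms of $v=u^{-1/2}\ge1$, the left side is the convex function $2v^{-6}+\theta(1+2v)^2$. At $v=1.47$ its value exceeds $1.0067$ and its derivative lies between $0$ and $0.012$. So it is at least $1.0067-0.012\cdot0.47>1$.

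(2) The first factor is concave, and its tangent line at $1/2$ is $4(0.625-u)$. The second factor is positive and at most $2(u-0.478)$. So the product is at most $8\cdot0.0735^2<0.044<\theta$.

(3) The left side is at least $8X^4+4\theta X^{-3/2}$. Split the first term into three equal parts and the second into eight. By the inequality of the means, the eleventh power of the sum is at least $11^{11}(8/3)^3(5/192)^8>1.1$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $n\ge3$, $n\ne4,6$. Then $\lambda_{a_n,b_n}^{\,n}<96/5$. Among coprime pairs $a\le b$ with $a+b\le n$, the number $\lambda_{a,b}$ is least exactly for $(a_n,b_n)$.
\end{lemma}
\begin{proof}
The number $\lambda_{a,b}$ strictly decreases in $a$ and in $b$. Its logarithm $h$ satisfies
$$
\cosh\frac{(a+b)h}2=2\cosh\frac{(b-a)h}2 .
$$
So $\lambda_{a,b}^{a+b}$ is a strictly increasing function of $\rho=(b-a)/(a+b)$. It equals $(2+\sqrt3)^2$ at $\rho=0$ and $\bigl((3+\sqrt5)/2\bigr)^3<18$ at $\rho=1/3$.

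Let $n\ne10$. Then $(a_n,b_n)$ has $\rho\le1/3$, which gives the first claim. It also has the least $\rho$ among coprime pairs with sum $n$. It remains to compare it with the most balanced pair of sum $n-1$. If $n$ is odd or divisible by $4$, that pair is at most $(a_n,b_n)$ in both entries, and we are done.

If $n=4k+2\ge14$, put $\eta=\log(2+\sqrt3)$ and $h_0=2\eta/(n-1)<0.203$. Every pair of sum less than $n$ has $h\ge h_0$. On the other hand,
$$
\cosh\frac{nh_0}2=\cosh\Bigl(\eta+\frac{h_0}2\Bigr)>2+\frac{\sqrt3}2h_0>2+4\sinh^2h_0=2\cosh2h_0 ,
$$
because $4\sinh^2h_0<0.83\,h_0$ in this range. So $(a_n,b_n)$ has $h<h_0$.

Finally let $n=10$. The best pair of sum at most $9$ is $(4,5)$, and the best coprime pair of sum $10$ is $(3,7)$. At $x=43/32$ we have
$$
(x^4-2)(x^5-2)>3.001,\qquad (x^3-2)(x^7-2)<2.6,\qquad x^{10}<19.195 .
$$
Hence $\lambda_{4,5}<43/32<\lambda_{3,7}$ and $\lambda_{4,5}^{10}<96/5$.
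\end{proof}

\end{document}
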